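\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\AP}{\operatorname{AP}}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Linear correlations of the primes\\ along arbitrary sparse sets of shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the common difference in the Green--Tao theorem can be prescribed up to a bounded factor, with very few exceptions. For every $k$ there is a $C$ such that, for all but $(\log X)^C$ integers $d\leq X/C$, there are at least $X(\log X)^{-k-o(1)}$ progressions of $k$ primes which start below $X$ and have common difference $jd$, for some $j\leq C$.

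As an application of the method, we show that the primes, and all their subsets of positive relative density, contain infinitely many $k$-term progressions whose common differences have only bounded prime factors.
\end{abstract}

\section{Introduction}

Linear correlations of arithmetic functions become harder as averaging is taken away. For the divisor function $\tau$, Bettin~\cite{Bet} obtains very precise results when one sums over the solutions of a homogeneous linear equation. Matthiesen~\cite{Mat} treats all systems of finite complexity by the transference method of Green and Tao. Browning~\cite{Bro} and Blomer~\cite{Blo} shorten the average over $h$ of $\sum_n\tau(n-h)\tau(n)\tau(n+h)$. The goal behind such work is a single shift $h$. Walsh~\cite{Wal} has recently reached it for any two generalized divisor functions, but for three factors it is open. It is also open for the primes, of which the divisor function is the traditional model.

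Here we consider the primes, and ask how few shifts are needed. Let
\[
\pi_k(X;h):=\#\{n\leq X:\ n,\ n+h,\ \dots,\ n+(k-1)h\text{ are all prime}\}.
\]
Hardy and Littlewood predict that $\pi_k(X;h)\gg X(\log X)^{-k}$ whenever $h$ is divisible by the primes up to $k$. For $k=2$, the Maynard--Tao theorem~\cite{May} shows that every $d$ has a bounded multiple $h$ with $\pi_2(X;h)\to\infty$. That method finds only about $\log M$ primes among $M$ given shifts, which is far too few to force a progression of length three. We obtain an analogue for every $k$, at the price of a polylogarithmic set of exceptions.

\begin{theo}\label{t1}
For every $k\geq3$ there is a constant $C=C(k)$ with the following property. If $X$ is large, then for all but at most $(\log X)^C$ positive integers $d\leq X/C$ there is an integer $1\leq j\leq C$ such that
\[
\pi_k(X;jd)\geq\frac{X}{(\log X)^k(\log\log X)^C}.
\]
\end{theo}

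Some multiplier $j$ is needed because of the local obstructions. Our proof gives neither a value for $C$ nor an asymptotic formula, and it leaves open whether the exceptional set can be removed.

The first application is immediate. Notice that it asks nothing of the set of differences except its size.

\begin{corol}\label{c1}
Let $\mathcal D$ be any set of positive integers with
\[
\limsup_{X\to\infty}\frac{\log\#(\mathcal D\cap[1,X])}{\log\log X}>C(k).
\]
Then there are infinitely many $k$-term progressions of primes with common difference $jd$, where $d\in\mathcal D$ and $1\leq j\leq C(k)$.
\end{corol}

For example, one can take $\mathcal D=\{\lfloor\exp(m^\alpha)\rfloor:m\geq1\}$ with $0<\alpha<1/C(k)$, or the integers composed of more than $C(k)$ given primes. In the second case we can also treat subsets of the primes.

\begin{theo}\label{t2}
For all $k\geq3$ and $\delta>0$ there is a $B$ such that every set of primes of relative upper density at least $\delta$ contains infinitely many $k$-term progressions whose common difference has no prime factor larger than $B$.
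\end{theo}

Dividing by the difference, we see that the ring $\Z[1/B!]$ contains infinitely many $\alpha$ for which $\alpha+1,\dots,\alpha+k$ are all prime elements.

Earlier refinements of the Green--Tao theorem~\cite{GT08} which restrict the difference are of two kinds. Those of the first kind give asymptotic formulae for most shifts. The results of~\cite{GT10,GTZ} cover almost all $h\leq X$, and those of~\cite{MRSTT} almost all $h\leq X^{1/3+\eps}$. They allow an exceptional set of polynomial size, and so say nothing about a given sparse set of shifts. Those of the second kind prove existence for structured sets of differences. Tao and Ziegler treat polynomial values~\cite{TZ08} and the interval $[1,(\log X)^C]$~\cite{TZ15}, and Shao~\cite{Sha} gives an explicit exponent for the latter. The narrow progressions of~\cite{TZ15} are the closest precursor of Theorem~\ref{t1}. The proofs depend on the additive structure of the set of differences, which is absent in Corollary~\ref{c1} and Theorem~\ref{t2}.

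We now sketch the argument. Given a set $D$ of shifts, we look at windows $x,x+Qd,\dots,x+(M-1)Qd$, with $d\in D$ and with $M,Q$ large constants. We would like to apply a relative Szemer\'edi theorem inside a window. This cannot be done directly, since a typical window contains no primes at all. Analytically, the diagonal terms in each use of the Cauchy--Schwarz inequality are too large by powers of $\log X$.

The first new ingredient is a generalized von Neumann inequality which is valid for a completely arbitrary set of differences (Lemma~\ref{words}). It removes a sieve weight from any correlation, using only a bounded number of its own correlations. This does not yield the usual non-negative dense model, which would need products of unboundedly many dual functions. It does allow us to replace the primes by a bounded \emph{signed} function in two places of a correlation at a time.

The second new ingredient is the observation that this suffices. It shows that the Cauchy--Schwarz inequality inside a window remains true when all diagonal terms are deleted (Proposition~\ref{pos}). We then prove a relative Szemer\'edi theorem which uses only off-diagonal correlations and this inequality (Proposition~\ref{formal}). Two sieve majorants are involved. One has a fixed level and determines the density at which Szemer\'edi's theorem is applied. The other has a tiny level and affects only the length of the window. Keeping these roles apart avoids a circular choice of parameters.

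Several ideas are borrowed. The weighted Cauchy--Schwarz argument and the treatment of dual functions in Section~\ref{sformal} follow Green and Tao~\cite{GT08} and Conlon, Fox and Zhao~\cite{CFZ}. Section~\ref{spos} is related to the densification method of~\cite{CFZ} and to the Hilbert space decompositions of~\cite{Gow}. Our formal calculus is in the spirit of reflection positivity~\cite{LS} and flag algebras~\cite{Raz}. The words in Lemma~\ref{words} resemble those in Shelah's proof of the Hales--Jewett theorem~\cite{She}.

Section~\ref{swin} states a general result, Theorem~\ref{t3}, from which Theorems~\ref{t1} and~\ref{t2} are derived in Sections~\ref{s1} and~\ref{s2}. Section~\ref{ssieve} constructs the sieve weights, and Section~\ref{s3} reduces Theorem~\ref{t3} to the two propositions just mentioned. Sections~\ref{swords} and~\ref{spos} prove the first of them, and Section~\ref{sformal} the second.

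\section{The general statement}\label{swin}

Let $X$ be a large integer. The letter $p$ denotes a prime, and we put
\[
L:=\log X,\qquad P:=\prod_{p\leq\sqrt L}p=X^{o(1)}.
\]
Let $M$ be a prime, $Q$ a multiple of $M!$, and $D$ a set of integers in $[1,X]$. For $d\in D$ let
\[
\mathcal S_d:=\{X<x\leq2X:\ (x+tQd,P)=1\text{ for }0\leq t<M\}.
\]
The numbers $tQd$ occupy $\omega_p(d)$ classes modulo $p$, where $\omega_p(d)=1$ if $p\mid Qd$ and $\omega_p(d)=M<p$ otherwise. Hence
\begin{equation}\label{sd}
|\mathcal S_d|\sim X\prod_{p\mid P}\Big(1-\frac{\omega_p(d)}p\Big)\gg X(\log L)^{-M}.
\end{equation}
A \emph{random window} is obtained by choosing $d$ uniformly in $D$ and then $x$ uniformly in $\mathcal S_d$. Its points are $x_t:=x+tQd$ for $0\leq t<M$.

\begin{theo}\label{t3}
Let $k\geq3$ and $\delta>0$. There are a prime $M$ and constants $C_0,c>0$, depending only on $k$ and $\delta$, such that the following holds for each multiple $Q$ of $M!$ and all $X$ large in terms of $k,\delta,Q$. Suppose that $L^{C_0}\leq|D|\leq e^{\sqrt L}$ and that $\mathcal A$ is a set of primes with
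\begin{equation}\label{hyp}
\P(x_t\in\mathcal A)\geq\delta\,\frac{\log L}L\qquad(0\leq t<M).
\end{equation}
Then there is a non-constant progression $t_1,\dots,t_k$ in $\{0,\dots,M-1\}$ with
\[
\P(x_{t_1},\dots,x_{t_k}\in\mathcal A)\geq c\Big(\frac{\log L}L\Big)^k.
\]
\end{theo}

\begin{remark}
Up to the end of Section~\ref{spos}, $o(1)$ refers to $X\to\infty$, uniformly in $D$ and $\mathcal A$, with all other parameters fixed. Implied constants may depend on those parameters, except that $O_m$ and $O_k$ indicate dependence on the subscript alone. We always assume $|D|\leq e^{\sqrt L}$.
\end{remark}

We write
\[
w(x,d):=\frac{X}{|\mathcal S_d|}\one_{\mathcal S_d}(x)\ll(\log L)^M,\qquad \Delta_t(y):=\E_{d\in D}\,w(y-tQd,d),
\]
so that $\P(x_t=y)=\Delta_t(y)/X$.

\section{The proof of Theorem~\ref{t1}}\label{s1}

Apply Theorem~\ref{t3} with $\delta=\frac12$, with $Q=M!$, and with $\mathcal A$ the set of all primes. For given $d$ and $t$, the point $x_t$ ranges over an interval of length $X$ containing $(1+o(1))X/L$ primes. For such a prime, the condition $x\in\mathcal S_d$ excludes $\omega_p(d)-1$ reduced classes modulo each $p\mid P$. By the fundamental lemma of the sieve and the Bombieri--Vinogradov theorem, a proportion
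\[
(1+o(1))\prod_{p\mid P}\Big(1-\frac{\omega_p(d)-1}{p-1}\Big)
\]
of the primes remains. Comparing with~\eqref{sd} gives
\[
\P(x_t\in\mathcal A)\sim\frac{P}{\varphi(P)L}\sim\frac{e^\gamma}2\,\frac{\log L}L,
\]
so~\eqref{hyp} holds for every $D$.

By Theorem~\ref{t3} and~\eqref{sd}, every set of $\lceil L^{C_0}\rceil$ integers in $[1,X]$ contains a $d$ such that
\[
\pi_k\big((M+2)QX;jd\big)\gg XL^{-k}(\log L)^{k-M}
\]
for some $j\leq MQ$. Thus fewer than $\lceil L^{C_0}\rceil$ integers $d\leq X$ lack this property. Theorem~\ref{t1} follows on rescaling $X$ and taking $C$ large.\qed

\section{The proof of Theorem~\ref{t2}}\label{s2}

Let $\mathcal A$ be the given set. There are arbitrarily large $X$ for which $\mathcal A$ has at least $\delta X/(2L)$ elements in $(X,2X]$. Take $M,C_0$ from Theorem~\ref{t3} with $\delta/4$ in place of $\delta$. Let $S$ consist of the first $\lceil C_0\rceil+1$ primes, and put
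\[
D:=\Big\{\prod_{p\in S}p^{e_p}:0\leq e_p<E\Big\},\qquad E:=\Big\lfloor\frac{L}{2\sum_{p\in S}\log p}\Big\rfloor.
\]
The set $D$ has an admissible size and lies in $[1,\sqrt X]$. Let $Q=B!$, where $B\geq\max(2M,\max S)$ will be chosen in terms of $M$ and $\delta$. All differences $jQd$ with $1\leq j<M$ are then $B$-smooth. It therefore suffices to verify~\eqref{hyp} with $\delta/4$.

Fix $t$. For $X+X^{2/3}<y\leq2X$ with $(y,P)=1$ we have $\Delta_t(y)\sim\frac P{\varphi(P)}\Delta^*(y)$, where
\[
\Delta^*(y):=\E_{d\in D}\prod_{B<p\leq\sqrt L}\xi_{p,d}(y),\qquad
\xi_{p,d}(y):=\frac{p-1}{p-M}\prod_{t'\neq t}\one_{p\nmid y+(t'-t)Qd}.
\]
Let $y$ be uniform among the reduced classes modulo $P$. Each $\xi_{p,d}$ has mean $1$, hence so does $\Delta^*$. The mean of $\xi_{p,d}\xi_{p,d'}$ is at most $1+2M/p$. It is at most $1$ unless $(t'-t)d\equiv(t''-t)d'\pmod p$ for some $t',t''\neq t$.

Let $q$ be a product of distinct primes in $(B,\sqrt L]$, with $\omega(q)$ prime factors. Given $d'$, such a congruence for every $p\mid q$ confines $d$ to at most $M^{2\omega(q)}$ reduced classes modulo $q$. By varying the exponent $e_2$, we see that each class has probability at most $1/\mathrm{ord}_q(2)+1/E$. Therefore
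\[
\E(\Delta^*-1)^2\leq\sum_{\substack{q>B\\ q\text{ odd, squarefree}}}\frac{(2M^3)^{\omega(q)}}{q\,\mathrm{ord}_q(2)}+O\Big(\frac{(\log L)^{2M^3}}{E}\Big).
\]
The series converges, by the classical argument for Romanoff's series~\cite{Rom}. Indeed, the $q$ with $\mathrm{ord}_q(2)\leq T$ divide $\prod_{i\leq T}(2^i-1)$, which has at most $T^2$ prime factors. The sum of $(2M^3)^{\omega(q)}/q$ over them is thus $O((\log 2T)^{2M^3})$.

Choose $B$ so that $\E|\Delta^*-1|\leq\delta/30$ for large $X$. By the Brun--Titchmarsh inequality, a reduced class modulo $P$ contains at most $3X/(\varphi(P)L)$ primes of $(X,2X]$. Hence
\[
\P(x_t\in\mathcal A)\geq\frac{P}{\varphi(P)L}\Big(\frac\delta2-\frac\delta{10}-o(1)\Big)\geq\frac\delta4\,\frac{\log L}L.
\]
This proves Theorem~\ref{t2}.\qed

\section{The sieve weights}\label{ssieve}

Let $2\leq Z<R\leq X$. Let $G:=\sum1/\varphi(e)$, summed over the squarefree $e\leq R$ whose prime factors all exceed $Z$. Selberg's sieve~\cite[Chapter 3]{HR} provides real numbers $\lambda_e$, supported on these $e$, with $\lambda_1=1$, $|\lambda_e|\leq1$ and $\sum_{e,e'}\lambda_e\lambda_{e'}/[e,e']=1/G$. Moreover
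\begin{equation}\label{G}
\log R\prod_{p\leq Z}\Big(1-\frac1p\Big)\leq G\leq\prod_{Z<p\leq R}\Big(1-\frac1p\Big)^{-1}.
\end{equation}
For $y\in\Z$ put $\rho_{Z,R}(y):=G\big(\sum_{e\mid y}\lambda_e\big)^2$. This equals $G$ if $y$ has no prime factor in $(Z,R]$.

\begin{lemma}\label{expand}
Let $h_1,\dots,h_m$ be integers with $|h_i|\leq X^2$, and let $\kappa:=G^m\prod_{Z<p\leq R}(1+4^m/p)$. Then $\prod_i\rho_{Z,R}(y+h_i)$ is a sum of at most $R^{2m}$ terms $\beta\one_{y\equiv r\,(q)}$. In each term $|\beta|\leq G^m$ and $q\leq R^{2m}$, and the prime factors of $q$ lie in $(Z,R]$. We have $\sum|\beta|/q\leq\kappa$. If the $h_i$ are distinct, then
\[
\sum\beta/q=1+O_m(\kappa L/Z).
\]
\end{lemma}

\begin{proof}
Expand the squares. The conditions $[e_i,e_i']\mid y+h_i$ are either inconsistent or define one class modulo the least common multiple $q$. A prime can be distributed among the $e_i,e_i'$ in at most $4^m$ ways, which gives the bound for $\sum|\beta|/q$.

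If the density of every system of conditions were $\prod_i[e_i,e_i']^{-1}$, the sum would be exactly $1$. This is the true density unless two of the moduli share a prime $p$. Such terms contribute $O_m(\kappa/p^2)$ to the idealized sum. They contribute $O_m(\kappa/p)$ to the true sum, and nothing unless $p$ divides $\prod_{i<j}(h_i-h_j)$. This product has $O_m(L)$ prime factors.
\end{proof}

Call a function on $\Z$ \emph{simple} if it is supported on $|y|\ll X$ and if $\Z$ can be split into $X^{o(1)}$ intervals, on each of which the function depends only on $y$ modulo $P$. The functions $w(\cdot,d)$ and $\Delta_t$ are simple. So is a product of boundedly many translates of simple functions by $O(X)$.

Suppose that $Z\geq L$ and $R^{8m}\leq X$, and let $\Theta$ be simple with $|\Theta|\leq1$. For distinct $h_i\ll X$, Lemma~\ref{expand} gives
\begin{equation}\label{corr}
\frac1X\sum_y\Theta(y)\prod_{i=1}^m\rho_{Z,R}(y+h_i)=\frac1X\sum_y\Theta(y)+O\Big(\frac{L^{c(m)}}Z+X^{-1/2}\Big),
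\end{equation}
with $c(m)=4^m+m+1$. Whether or not the $h_i$ are distinct, the left side is $O(L^{c(m)})$.

We now construct the majorant of fixed level. Put
\[
m_0:=k2^k,\qquad c_0:=\frac1{32m_0}.
\]
Let $n>8m_0$ be an integer, and define
\[
\nu(y):=V^{-1}\one_{(y,P')=1}\,\rho_{X^{1/n},X^{1/(8m_0)}}(y),\qquad P':=\prod_{L^2<p\leq X^{1/n}}p,\qquad V:=\frac{\varphi(P')}{P'}.
\]
By Mertens' theorem $V\sim2n(\log L)/L$. By~\eqref{G}, the corresponding $G$ lies between $(e^{-\gamma}+o(1))n/(8m_0)$ and $n$. An integer $1\leq y\leq X^2$ has at most $2n$ prime factors above $X^{1/n}$. Hence, for large $X$,
\begin{equation}\label{nu}
\nu(y)\geq c_0\frac L{\log L}\quad(y>X\text{ prime}),\qquad \nu(y)\leq\frac{n16^n}V\one_{(y,P')=1}\quad(1\leq y\leq X^2).
\end{equation}

\begin{lemma}\label{lnu}
Let $t_1,\dots,t_m$ be distinct and let $X$ be large. Then $\E\prod_i\nu(x_{t_i})\leq e^{O_m(n)}$. If $m\leq m_0$, then
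\[
\E\prod_i\nu(x_{t_i})=1+O_k(n^{-n/3}).
\]
\end{lemma}

\begin{proof}
We use the fundamental lemma in the following form~\cite[Theorem 2.5]{HR}. Let $u\geq1$. From $Y$ consecutive integers remove $\omega_p\leq\min(m,p-1)$ classes modulo each $p\leq Y^{1/u}$. Then the proportion left is
\[
\prod_p\Big(1-\frac{\omega_p}p\Big)\Big(1+O_m\big(u^{-9u/10}+e^{-\sqrt{\log Y}}\big)\Big).
\]

Fix $d$, and fix the class of $x$ modulo $Pq$, where $q\leq X^{1/4}$ is coprime to $PP'$. Then $x$ runs through at least $X^{2/3}$ consecutive terms of a progression. The condition $p\nmid\prod_ix_{t_i}$ removes $m$ classes for each $p\mid P'$ not dividing $d$, and $\sum_{p\mid(d,P')}1/p=o(1)$. So the probability that all $x_{t_i}$ are coprime to $P'$ is $V^m(1+O_m(n^{-n/2}))$ for large $X$.

The first claim follows from the case $q=1$ and~\eqref{nu}. For the second, expand the Selberg weights by Lemma~\ref{expand}, in which $\kappa\leq n^{O_k(1)}$, and apply the above to each term.
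\end{proof}

\section{Proof of Theorem~\ref{t3}}\label{s3}

Given $n$ as above, define
\[
a(t,y):=c_0\frac L{\log L}\one_{y\in\mathcal A}\one_{t<M/2},\qquad b(t,y):=\nu(y)-a(t,y).
\]
By~\eqref{nu}, both lie in $[0,L]$ at all points $(t,x_t)$. We need a notation for their off-diagonal correlations.

Let $t,u_0,u_1,\dots$ be formal variables.
\begin{itemize}
\item A \emph{form} is $t+\sum_ic_iu_i$, with integer coefficients, finitely many of them non-zero.
\item A \emph{monomial} is a formal product $f_1(\ell_1)\cdots f_m(\ell_m)$, where $m\geq0$, the forms $\ell_i$ are distinct, and each $f_i$ is one of the symbols $a,b$.
\item An \emph{expression} is a real linear combination of monomials. The symbol $\nu$ stands for $a+b$.
\end{itemize}
Give the variables independent uniform values in $\Z/M\Z$, independently of the random window, and identify $\Z/M\Z$ with $\{0,\dots,M-1\}$. Define a linear functional on expressions by
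\begin{equation}\label{T}
\T\big(f_1(\ell_1)\cdots f_m(\ell_m)\big):=\E\Big(\one_{\ell_1,\dots,\ell_m\text{ take distinct values}}\prod_if_i(\ell_i,x_{\ell_i})\Big).
\end{equation}

We may declare some variables other than $t$ to be \emph{bound}, the others being \emph{free}. This has no effect on $\T$, but it governs multiplication: before multiplying, we rename the bound variables of each factor so that they occur nowhere else. For example, $Y=a(t+u)$ with $u$ bound should be read as $\E_u\,a(t+u)$, and $Y^2=a(t+u)a(t+u')$.

An expression is \emph{averaged} if every form in it involves a bound variable. Constants are averaged. The product of an averaged expression with any expression is again an expression, because no form is repeated.

The main step is the following. It is proved in Section~\ref{spos}.

\begin{prop}\label{pos}
Let $\Pi$ be a monomial with no bound variables, let $Y_1,\dots,Y_r$ be averaged monomials, and let $\eta>0$. There are $M_0$ and $C_0$, depending only on these data and on $k,n$, with the following property. If $M\geq M_0$, $|D|\geq L^{C_0}$ and $X$ is large, then the matrix $\big(\T(\Pi Y_iY_j)\big)_{i,j}$ differs in each entry by at most $\eta$ from a positive semidefinite matrix.
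\end{prop}

The second step concerns sequences of functionals $\T_n$. A sequence of numbers is \emph{negligible} if it is $O(e^{-An})$ for every fixed $A$. The symbols $\approx$, $\lesssim$, $\gtrsim$ denote relations that hold up to a negligible error. We put $\AP(F):=\prod_{j=0}^{k-1}F(t+ju)$.

\begin{prop}\label{formal}
Let $\T_n$ be linear functionals on expressions, with $\T_n(1)=1$. Suppose that the following hold for all fixed choices of the expressions involved.
\begin{enumerate}
\item[(T0)] An integral linear substitution of non-zero determinant which takes forms to forms leaves $\T_n$ unchanged for large $n$.
\item[(T1)] On a monomial, $0\leq\T_n\leq e^{O(n)}$ for large $n$.
\item[(T2)] $\T_n\big(\nu(\ell_1)\cdots\nu(\ell_m)\big)\approx1$ for distinct forms $\ell_i$ and $m\leq m_0$.
\item[(T3)] If $\Pi$ is a monomial with no bound variables and $Y,Y'$ are averaged, then
\[
\T_n(\Pi Y^2)\gtrsim0,\qquad\T_n(\Pi YY')^2\lesssim\T_n(\Pi Y^2)\,\T_n(\Pi Y'^2).
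\]
\item[(T4)] $\T_n(a(t))\geq\delta_0$ for some fixed $\delta_0>0$.
\end{enumerate}
Then $\limsup_n\T_n(\AP(a))>0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t3}]
Enumerate the countably many systems $(\Pi;Y_1,\dots,Y_r)$. For each $n>8m_0$, choose a prime $M\geq n^n$ and a number $C_0$ for which Proposition~\ref{pos} applies to the first $n$ systems with $\eta=n^{-n}$.

Suppose that the theorem is false. Then it fails for these $M,C_0$ and $c=1/n$. So there is a $Q$ for which counterexamples $(D,\mathcal A)$ exist with arbitrarily large $X$. Choose one with $X$ so large that those applications of Proposition~\ref{pos} are valid, and that Lemma~\ref{lnu} holds for $m\leq n$. Let $\T_n$ be the functional~\eqref{T}.

Property (T0) holds because the substitution is invertible modulo $M$ for large $n$. Two fixed distinct forms agree with probability $1/M\leq n^{-n}$, so Lemma~\ref{lnu} gives (T1) and (T2). Property (T3) follows from Proposition~\ref{pos} and (T1). Finally,~\eqref{hyp} gives (T4) with $\delta_0=c_0\delta/2$.

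A progression modulo $M$ whose terms lie in $[0,M/2)$ is a progression in $\Z$. Since we have a counterexample, $\T_n(\AP(a))\leq c_0^k/n$. This contradicts Proposition~\ref{formal}.
\end{proof}

\section{The Cauchy--Schwarz inequality for arbitrary shifts}\label{swords}

We define sets $\mathcal W_j$ of words of length $2^j$ in the letters $0,\dots,j$. Let $\mathcal W_0$ consist of the word $0$. Let $\mathcal W_{j+1}$ consist of the words obtained from a word of $\mathcal W_j$ by replacing each letter $\alpha$ with one of the pairs $(\alpha,j+1)$ and $(j+1,\alpha)$. Different choices give different words, so $|\mathcal W_{j+1}|=2^{2^j}|\mathcal W_j|$. Every word contains the letter $0$ exactly once.

Let $\mathcal I$ be a finite set. Let $h_0=0$ and $h_1,\dots,h_m$ be integer-valued functions on $\mathcal I$, of size $O(X)$. For $\sigma\in\mathcal W_j$ with $j\leq m$, and $(\iota_v)\in\mathcal I^{2^j}$, put $h_\sigma:=\sum_vh_{\sigma_v}(\iota_v)$. Also put $\iota_\sigma:=\iota_v$, where $v$ is the place of the letter $0$ in $\sigma$.

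\begin{lemma}\label{words}
Let $\Psi:\Z\times\mathcal I\to\R$ be supported on $|y|\ll X$, and let $F_1,\dots,F_m:\Z\to[-1,1]$. Then
\[
\Big|\frac1X\sum_y\E_{\iota}\,\Psi(y,\iota)\prod_{i=1}^mF_i(y+h_i(\iota))\Big|^{|\mathcal W_m|}\ll\frac1X\sum_y\E_{(\iota_v)}\prod_{\sigma\in\mathcal W_m}\Psi(y+h_\sigma,\iota_\sigma).
\]
\end{lemma}

\begin{proof}
For $0\leq j\leq m$ let
\[
I_j:=\frac1X\sum_y\E_{(\iota_v)}\prod_{\sigma\in\mathcal W_j}\Big(\Psi(y+h_\sigma,\iota_\sigma)\prod_{i>j}F_i\big(y+h_\sigma+h_i(\iota_\sigma)\big)\Big).
\]
It suffices to prove $|I_j|^{2^N}\ll I_{j+1}$, where $N=2^j$.

Replace $y$ by $y-\sum_vh_{j+1}(\iota_v)$. The factor $F_{j+1}$ belonging to $\sigma$ is then independent of the variable $\iota_\sigma$. For fixed $y$, the product of all the factors $F_{j+1}$ can therefore be written as $\prod_vG_v$, where $|G_v|\leq1$ and $G_v$ does not depend on $\iota_v$. Let $\Phi$ be the product of the other factors. One application of the Cauchy--Schwarz inequality in each variable gives
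\[
\Big|\E\,\Phi\prod_vG_v\Big|^{2^N}\leq\E_{(\iota_v^0),(\iota_v^1)}\prod_{\epsilon\in\{0,1\}^N}\Phi\big((\iota_v^{\epsilon_v})_v\big).
\]
We sum over the $O(X)$ relevant values of $y$, using H\"older's inequality.

In the resulting sum, the factor $\Psi$ indexed by $(\sigma,\epsilon)$ is evaluated at $y+\sum_v(h_{\sigma_v}-h_{j+1})(\iota_v^{\epsilon_v})$. Now replace $y$ by $y+\sum_v\big(h_{j+1}(\iota_v^0)+h_{j+1}(\iota_v^1)\big)$. This point becomes
\[
y+\sum_v\Big(h_{\sigma_v}(\iota_v^{\epsilon_v})+h_{j+1}(\iota_v^{1-\epsilon_v})\Big)=y+h_{\sigma'},
\]
where $\sigma'\in\mathcal W_{j+1}$ is the word determined by $\sigma$ and $\epsilon$. The factors $F_i$ with $i>j+1$ move in the same way, so the sum is $I_{j+1}$.
\end{proof}

\begin{corol}\label{remove}
Given $s,H,n$, there are $A\geq2$, $0<\theta\leq1/n$ and $C_0$, depending only on $s,H,n$, such that $\rho:=\rho_{L^A,X^\theta}$ has the following property when $|D|\geq L^{C_0}$.

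Let $m\leq2s$, and let $h_1,\dots,h_m$ be distinct non-zero linear forms in $(d,d')$ with bounded integer coefficients. Let $\Theta(\cdot\,;d,d')$ be simple, with $|\Theta|\leq1$, and let $|F_i|\leq1$. Then
\begin{align}
\frac1X\sum_y\E_{d,d'\in D}\,\Theta(y;d,d')\Big(\prod_i\rho(y+h_i)-1\Big)&\ll L^{-H},\label{r1}\\
\frac1X\sum_y\E_{d,d'\in D}\,\Theta(y;d,d')\,(\rho(y)-1)\prod_iF_i(y+h_i)&\ll L^{-H}.\label{r2}
\end{align}
\end{corol}

\begin{proof}
Let $N=|\mathcal W_{2s}|\geq2s$, and take $\theta\leq\min(1/n,1/(8N))$. A non-zero linear form in $(d,d')$ takes any given value with probability at most $1/|D|$. So~\eqref{corr} shows that the left side of~\eqref{r1} is
\begin{equation}\label{r3}
\ll L^{c(N)}(L^{-A}+L^{-C_0}).
\end{equation}

For~\eqref{r2}, apply Lemma~\ref{words} with $\mathcal I=D^2$ and $\Psi=(\rho-1)\Theta$. Two distinct words differ at some place $v$. Fixing the other variables, we see that their shifts $h_\sigma$ agree with probability at most $1/|D|$. When all the shifts are distinct, we expand $\prod_\sigma(\rho(y+h_\sigma)-1)$ and apply~\eqref{corr}, and the main terms cancel. Thus the right side in Lemma~\ref{words} also satisfies the bound~\eqref{r3}. Take $A=C_0=c(N)+NH$.
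\end{proof}

\section{Proof of Proposition~\ref{pos}}\label{spos}

Let $s\geq1$ bound the number of factors in each $\Pi Y_iY_j$. Take $\rho$ and $C_0$ from Corollary~\ref{remove} with $H=6s+30$.

If $\nu(y)\neq0$, then $y$ has no prime factor in $(L^A,X^\theta]$. So~\eqref{G} and~\eqref{nu} give
\begin{equation}\label{K}
\nu(y)\leq K\rho(y)\qquad(1\leq y\leq X^2),
\end{equation}
with $K\geq1$ depending only on $k,n,s$. It is essential that $K$ does not depend on $M$.

\subsection{Links}

Let $\mathcal X$ be the probability space of pairs $(t,x_t)$, with $t$ uniform and independent of the window. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mathcal X)$, and we regard $\rho$ as a function on $\mathcal X$.

Fix $t$. A \emph{link} at $t$ is a function of $y$ of the shape
\[
\pm\E\Big(\prod_{t'\in I}F_{t'}(x_{t'})\ \Big|\ x_t=y\Big),\qquad t\notin I,\quad|I|\leq s,\quad|F_{t'}|\leq\min(L,1+\rho).
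\]
We also put $U_I(t,y):=\E\big(\prod_{t'\in I}\rho(x_{t'})\mid x_t=y\big)$.

\begin{lemma}\label{good}
There is a set $\mathcal X_0\subseteq\mathcal X$, whose complement has measure $O(L^{-s-1})$, with the following properties.
\begin{enumerate}
\item[(i)] We have $U_I(t,y)\leq2$ whenever $(t,y)\in\mathcal X_0$, $t\notin I$ and $|I|\leq s$.
\item[(ii)] For any two links $\phi,\phi'$ at $t$, we have $\E\big(\one_{\mathcal X_0}(\rho-1)\phi\phi'\big)=o(1)$ uniformly, where the functions are evaluated at $(t,x_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal X_1$ be the set where $\Delta_t(y)\geq L^{-s-1}$. Its complement has measure $O(L^{-s-1})$. For functions $\Phi,\Phi'$ of $(x,d)$ and $\psi$ of $y$, we have
\begin{align*}
&\E\Big(\one_{\mathcal X_1}\psi(x_t)\,\E(\Phi\mid x_t)\,\E(\Phi'\mid x_t)\Big)\\
&\qquad=\frac1X\sum_y\E_{d,d'}\,\Theta(y;d,d')\,\psi(y)\,\Phi(y-tQd,d)\,\Phi'(y-tQd',d'),
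\end{align*}
where
\[
\Theta:=\one_{\mathcal X_1}(t,y)\,\frac{w(y-tQd,d)\,w(y-tQd',d')}{\Delta_t(y)}
\]
is simple and at most $L^{s+2}$. The other points of the two windows are $y+(t'-t)Qd$ and $y+(t'-t)Qd'$, so Corollary~\ref{remove} applies.

By~\eqref{r1}, the mean square of $\one_{\mathcal X_1}(U_I-1)$ is $O(L^{s+2-H})$. Let $\mathcal X_0$ be the subset of $\mathcal X_1$ on which (i) holds. Then $\mathcal X_1\setminus\mathcal X_0$ has measure $O(L^{s+2-H})$.

By~\eqref{r2}, the mean in (ii) is $O(L^{3s+2-H})$ if $\mathcal X_0$ is replaced by $\mathcal X_1$. Since $\rho\leq L\tau^2$, we have $\|\rho\|\ll L^9$. Also links are bounded by $L^s$. By the Cauchy--Schwarz inequality, the set $\mathcal X_1\setminus\mathcal X_0$ therefore contributes $O(L^{2s+9+(s+2-H)/2})=o(1)$.
\end{proof}

Restricting $a$ and $b$ to $\mathcal X_0$ changes each entry of our matrix by $O(1/L)$. We assume from now on that this has been done.

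Let $\mathcal C$ be the set of functions on $\mathcal X$ which vanish outside $\mathcal X_0$ and which, for each $t$, agree on $\mathcal X_0$ with a convex combination of links at $t$. It is a compact, convex and symmetric subset of a finite-dimensional space. By (i), its elements are bounded by $2^{s+1}$.

Let $f\in\{a,b\}$, and let $T$ be fixed. By~\eqref{corr} we have $\langle\rho,1\rangle=1+o(1)$. So~\eqref{K} and (ii) give
\begin{equation}\label{key}
|\langle f,g\rangle|\leq K\langle\rho,1\rangle^{1/2}\langle\rho,g^2\rangle^{1/2}=K\|g\|+o(1)\qquad(g\in T\mathcal C).
\end{equation}

\subsection{Replacing two factors at a time}

We extend the definition~\eqref{T} to products of at most $s$ arbitrary functions on $\mathcal X$ at distinct forms.

\begin{lemma}\label{two}
Let $f\in\{a,b\}$, $K_1\geq K$ and $\eta>0$. For large $X$ there is a function $g$ on $\mathcal X$, bounded in terms of $s,K_1,\eta$ alone, with the following property. In any such product whose factors are bounded by $K_1\min(L,1+\rho)$, replacing one or two occurrences of $f$ by $g$ changes $\T$ by at most $\eta$.
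\end{lemma}

\begin{proof}
Put $K_2:=2^{s+1}K_1^s$ and $J(g):=2\langle f,g\rangle-\|g\|^2$. Let $J_T$ be the maximum of $J$ on $T\mathcal C$. It is non-decreasing in $T$, and~\eqref{key} gives $0\leq J_T\leq K^2+o(1)$.

Let $0<\eps<1$. By the pigeonhole principle, there is a $T=(1+K_2)^i$ with $0\leq i\leq2K_1^2/\eps^2$ such that $J_{(1+K_2)T}\leq J_T+\eps^2$. Let $g\in T\mathcal C$ attain $J_T$. Then $|g|\leq2^{s+1}T$. Since $J(g)\geq0$, we also have $\|g\|\leq3K$ by~\eqref{key}.

If $\phi\in K_2T\mathcal C$, then $J(g\pm\eps\phi)\leq J(g)+\eps^2$. Expanding this gives
\begin{equation}\label{var}
|\langle f-g,\phi\rangle|\leq\tfrac12\eps\,(1+\|\phi\|^2).
\end{equation}

Now replace an occurrence of $f$, at the form $\ell$, by $g$. This changes $\T$ by $\pm\langle f-g,\phi\rangle$. Here $\phi$ is the conditional expectation, given $(\ell,x_\ell)$, of the product of the other factors and of the indicator in~\eqref{T}. As $f$ and $g$ vanish outside $\mathcal X_0$, we may restrict $\phi$ to $\mathcal X_0$. For the first replacement we have $\phi\in K_1^s\mathcal C$, and so $\|\phi\|\leq K_2$.

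For the second replacement, one of the other factors is $g$, say at the form $\ell'$. Hence $\phi\in K_2T\mathcal C$. We need a bound for $\|\phi\|$ which is independent of $T$. Let $\Xi$ be the absolute value of the product of the indicator and of the factors at forms other than $\ell,\ell'$. By (i), the conditional expectation of $\Xi$ given $(\ell,x_\ell)$ is at most $K_2$ on $\mathcal X_0$. The same holds given $(\ell',x_{\ell'})$. Two uses of this, with the Cauchy--Schwarz inequality, give
\[
\|\phi\|^2\leq K_2\,\E\big(\Xi\,g(\ell',x_{\ell'})^2\big)\leq K_2^2\|g\|^2\leq9K^2K_2^2.
\]
By~\eqref{var}, the total change is at most $\eps(1+9K_1^2K_2^2)$. Choose $\eps$ accordingly.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{pos}}

Regard the factors of $Y_1,\dots,Y_r$ as separately labelled. A given label occurs at most twice in each product $\Pi Y_iY_j$.

We treat the labels one after another. At each step we use Lemma~\ref{two} to replace the labelled factor by one and the same bounded function in all the products. We then enlarge $K_1$ to cover the bound for this function. In this way we change each entry of the matrix by at most $\eta/2$, and all the labelled factors become functions bounded by some $K_3\geq1$. The number $K_3$ depends only on the data of the proposition and on $k,n$.

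Let $\widetilde Y_i$ be the actual average, over the bound variables of $Y_i$, of the product of the corresponding bounded functions. Let $\widetilde\Pi\geq0$ be the product of the factors of $\Pi$ and of the indicator that their forms take distinct values. These are functions of the window and the free variables. The matrix
\[
\big(\E\,\widetilde\Pi\,\widetilde Y_i\widetilde Y_j\big)_{i,j}
\]
is positive semidefinite.

It differs from our modified matrix only through those values of the variables at which the forms of $\Pi$ are distinct but some other pair of forms agrees. If $M$ is large in terms of the coefficients, these values have probability at most $s^2/M$. For each of them, the expectation over the window is at most $2K^sK_3^s$ in absolute value, by~\eqref{K} and~\eqref{corr}. The difference is therefore at most $2s^2(KK_3)^s/M$, which is below $\eta/4$ for $M\geq M_0$.\qed

\section{The completion of the proof of Theorem~\ref{t3}}\label{sformal}

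It remains to prove Proposition~\ref{formal}. We write $\T$ for $\T_n$, and we use (T0) freely to change variables. From now on $o(1)$ refers to $n\to\infty$. By (T1), every fixed expression has $|\T|\leq e^{O(n)}$. Multiplying a negligible quantity by such a factor, or taking a root of it, leaves it negligible.

\subsection{Dual expressions}

An expression $F$ is \emph{unary} if $t$ is its only free variable. We then write $F(\ell)$ for the result of substituting a form $\ell$ in other variables for $t$. Every unary expression can be written as $Y_0+a(t)Y_1+b(t)Y_2$ with the $Y_i$ averaged. The averaged unary expressions form a commutative algebra $\mathcal R$, if we identify monomials that differ only in the names of bound variables.

Given unary $F_\omega$ for $\omega\in\{0,1\}^{k-1}\setminus\{0\}$, put
\[
\mathcal D(F_\omega):=\prod_{\omega\neq0}F_\omega(t+\omega\cdot\mathbf h)\in\mathcal R,
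\]
where $\mathbf h$ is a vector of $k-1$ new bound variables.

Call $N\in\mathcal R$ \emph{null} if $\T(NF)\approx0$ for every unary $F$. Then $\T$ is negligible on every expression with a factor $N(\ell)$: change variables so that $\ell=t$, and declare all the other variables bound. It follows that the null elements form an ideal, and that $\mathcal D(F_\omega)$ is null if one of the $F_\omega$ is null.

By (T3), $N$ is null as soon as $\T(N^2)\approx0$ and $\T(\nu N^2)\approx0$. Hence (T2) gives
\begin{equation}\label{null}
\mathcal D(F_\omega)-1\text{ is null if every }F_\omega\text{ is }\nu\text{ or }1.
\end{equation}

Call $g\in\mathcal R$ \emph{positive} if it is the sum of a null element and a non-negative combination of averaged monomials. Products of positive elements are positive. So is $\mathcal D(F_\omega)$, if every $F_\omega$ is $a$, $b$ or positive. For positive $g,g_i$ and any forms $\ell_i$, property (T1) gives
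\begin{equation}\label{posit}
\T(ag)\gtrsim0,\qquad\T(bg)\gtrsim0,\qquad\T\Big(\prod_ig_i(\ell_i)\Big)\gtrsim0.
\end{equation}

Call $g$ \emph{tame} if both $g$ and $1-g$ are positive. A \emph{dual} is an element $\phi=\mathcal D(F_\omega)$ in which every $F_\omega$ is $a$ or is tame.

Duals are tame. To see this, let $F_\omega'=b$ if $F_\omega=a$, and $F_\omega'=1-F_\omega$ otherwise. Expanding shows that $\mathcal D(F_\omega+F_\omega')-\phi$ is positive. By~\eqref{null}, it differs from $1-\phi$ by a null element.

\begin{lemma}\label{orth}
If $\phi_1,\dots,\phi_m$ are duals, then $\T\big((\nu-1)\phi_1\cdots\phi_m\big)\approx0$.
\end{lemma}

\begin{proof}
Write $\phi_i=\mathcal D(F_{i,\omega})$, with variables $\mathbf h^{(i)}$. Take new vectors of variables $\mathbf z^0,\mathbf z^1$. Substitute $\mathbf h^{(i)}+\mathbf z^1-\mathbf z^0$ for $\mathbf h^{(i)}$, and $t+\sum_jz_j^0$ for $t$. Our expression becomes
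\[
\prod_{\omega\in\{0,1\}^{k-1}}\Phi_\omega\Big(t+\sum_jz_j^{\omega_j}\Big),
\]
where $\Phi_0=\nu-1$, and $\Phi_\omega(t)=\prod_iF_{i,\omega}(t+\omega\cdot\mathbf h^{(i)})$ for $\omega\neq0$. We now regard the $\mathbf h^{(i)}$ as free.

For a given $j$, this is a product $Y_0Y_1$. Here $Y_\epsilon$ consists of the factors with $\omega_j=\epsilon$, and it is averaged once $z_j^\epsilon$ is declared bound. By (T3) and (T1), it suffices to prove $\T(Y_0^2)\approx0$. The expression $Y_0^2$ has the same shape as before, with the $j$-th coordinate of the index of each $\Phi_\omega$ set to $0$. After doing this for every $j$, all the factors are $\nu-1$. The claim then follows from (T2).
\end{proof}

\subsection{The dense model}

A \emph{Bernstein polynomial} in $\phi_1,\dots,\phi_m$ is a sum
\[
\sum_{0\leq i_1,\dots,i_m\leq N}\beta_{i_1,\dots,i_m}\prod_{j=1}^m\binom N{i_j}\phi_j^{i_j}(1-\phi_j)^{N-i_j}
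\]
with rational coefficients $\beta_{i_1,\dots,i_m}\in[0,1]$. It is tame if the $\phi_j$ are tame.

By iteration we construct a countable family of duals $\phi_1,\phi_2,\dots$ with the following closure property. If $g$ is a Bernstein polynomial in finitely many $\phi_i$, then every $\mathcal D(F_\omega)$ with $F_\omega\in\{a,g\}$ belongs to the family.

If $F$ is a product of factors $\phi_i$ and $1-\phi_i$, then~\eqref{posit} and Lemma~\ref{orth} give
\[
0\lesssim\T(aF)\lesssim\T(\nu F)\approx\T(F)\lesssim1.
\]
Pass to a subsequence along which $\T(F)$ and $\T(aF)$ converge for every polynomial $F$ in the $\phi_i$.

We use Hausdorff's moment theorem~\cite{HS}: a linear functional on polynomials which is non-negative on all products of the $x_i$ and $1-x_i$ is integration against a positive measure on the cube. It gives a probability measure $\mu$ on $[0,1]^{\mathbb N}$ and a measure $\mu_a$, with $0\leq\mu_a\leq\mu$, such that
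\[
\T(F)\to\int F\,d\mu,\qquad\T(aF)\to\int F\,d\mu_a.
\]
Write $d\mu_a=a^\sharp d\mu$, where $0\leq a^\sharp\leq1$.

Given $0<\eps<\delta_0/2$, choose a Bernstein polynomial $g$ with $\int|a^\sharp-g|\,d\mu\leq\eps$. By (T4),
\begin{equation}\label{mean}
\lim\T(g)\geq\delta_0/2.
\end{equation}
The dual expression with all entries equal to $a-g$ is a signed sum of fewer than $2^{2^{k-1}}$ of the $\phi_i$. Also $\T((a-g)\phi_i)\to\int(a^\sharp-g)\phi_i\,d\mu$. Hence
\begin{equation}\label{unif}
\Big|\T\Big(\prod_{\omega\in\{0,1\}^{k-1}}(a-g)(t+\omega\cdot\mathbf h)\Big)\Big|\leq2^{2^{k-1}}\eps+o(1).
\end{equation}

\subsection{Counting progressions}

We first compare $\T(\AP(a))$ with $\T(\AP(g))$. For $0\leq j<k$ put
\[
\ell_j:=t+\sum_{i=0}^{k-1}(j-i)u_i.
\]
After a change of variables these forms are $t+ju$. Notice that $\ell_j$ involves every $u_i$ except $u_j$.

By telescoping, the difference $\T(\AP(a))-\T(\AP(g))$ is a sum of $k$ terms $\T(\prod_jF_j(\ell_j))$. In each term one factor $F_{j_0}$ is $a-g$, and the others are $a$ or $g$. For $j\neq j_0$, let $\nu_j=\nu$ if $F_j=a$, and $\nu_j=1$ if $F_j=g$.

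For a set $J$ of indices with $j_0\notin J$, we split each variable $u_i$ with $i\in J$ into $u_i^0$ and $u_i^1$. We write $\ell_j^\omega$ for $\ell_j$ with $u_i$ replaced by $u_i^{\omega_i}$. Put
\[
T_J:=\T\bigg(\prod_{j\notin J}\ \prod_{\omega\in\{0,1\}^J}F_j(\ell_j^\omega)\ \prod_{j\in J}\ \prod_{\omega\in\{0,1\}^{J\setminus\{j\}}}\nu_j(\ell_j^\omega)\bigg).
\]
The forms displayed here are distinct, and $T_\emptyset$ is the term to be bounded. We claim that
\begin{equation}\label{step}
T_J^2\lesssim T_{J\cup\{i\}}\qquad(i\notin J\cup\{j_0\}).
\end{equation}
Write $T_J=\T(\Pi Y)$, where $\Pi=\prod_\omega F_i(\ell_i^\omega)$. The remaining product $Y$ is averaged once $u_i$ is declared bound.

Suppose that $F_i=a$, and let $\Pi_\nu$ be $\Pi$ with $a$ replaced by $\nu$. Then $\Pi_\nu-\Pi$ is a sum of monomials. So (T3) and (T2) give
\[
T_J^2\lesssim\T(\Pi)\,\T(\Pi Y^2)\lesssim\T(\Pi_\nu)\,\T(\Pi_\nu Y^2)\approx T_{J\cup\{i\}}.
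\]
If $F_i=g$, then $\Pi$ is itself averaged, and $\T(\Pi^2)\lesssim1$ by~\eqref{posit} and tameness. Hence $T_J^2\lesssim\T(\Pi^2)\T(Y^2)\lesssim T_{J\cup\{i\}}$. This proves~\eqref{step}.

When $J$ contains every index except $j_0$, we have
\[
T_J=\T\Big(W\prod_\omega(a-g)(\ell_{j_0}^\omega)\Big),
\]
where $W$ is the product of the factors $\nu_j$. It is averaged once $u_{j_0}$ is declared bound.

We may replace $W$ by $1$ with a negligible error. Indeed, the error is a signed sum of terms $\T(\Pi\,Y(W-1))$, where $\Pi$ is a product of factors $a(\ell_{j_0}^\omega)$ and $Y$ is a product of factors $g(\ell_{j_0}^\omega)$. By (T3) and (T1), it suffices to show that $\T(\Pi_\nu(W-1)^2)\approx0$. This follows from (T2), since at most $k2^{k-1}\leq m_0$ forms occur.

After this replacement and a change of variables, $T_J$ is the quantity bounded in~\eqref{unif}. Applying~\eqref{step} $k-1$ times, we obtain
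\begin{equation}\label{count}
|\T(\AP(a))-\T(\AP(g))|\leq2k\,\eps^{1/2^{k-1}}+o(1).
\end{equation}

Finally we bound $\T(\AP(g))$ from below. By Szemer\'edi's theorem~\cite{Sze}, there is an $N=N(k,\delta_0)$ such that every subset of $\{0,\dots,N-1\}$ with at least $\delta_0N/4$ elements contains a $k$-term progression. For $I\subseteq\{0,\dots,N-1\}$ put
\[
q_I:=\T\Big(\prod_{i\in I}g(t+iu)\prod_{i\notin I}(1-g)(t+iu)\Big).
\]
By~\eqref{posit} we have $q_I\gtrsim0$. Also $\sum_Iq_I=1$ and $\sum_I|I|q_I=N\T(g)$. By~\eqref{mean}, the sets with $|I|\geq\delta_0N/4$ therefore have total weight at least $\delta_0/4-o(1)$.

There are at most $N^2$ progressions of length $k$ in $\{0,\dots,N-1\}$. For each of them, the sets $I$ containing it have total weight $\T(\AP(g))$, by (T0). Hence
\[
\T(\AP(g))\geq\frac{\delta_0}{4N^2}-o(1).
\]
This bound does not depend on $\eps$. Taking $\eps$ small in~\eqref{count}, we conclude that $\limsup_n\T_n(\AP(a))>0$. This proves Proposition~\ref{formal}, and with it Theorem~\ref{t3}.\qed

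\end{document}
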